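\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\DeclareMathOperator{\WRT}{WRT}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Homological blocks for fibered knots and open books]{Witten--Reshetikhin--Turaev invariants and homological blocks for fibered knots and open books}
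\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integrality conjecture of Gukov--Manolescu, in the form given by Park, for every fibered knot and every simple Lie algebra: the loop expansion of the colored Jones polynomials comes from a power series whose coefficients are integral Laurent polynomials.
We then attach a two-variable homological block to every fibered knot in an integral homology sphere.
The Witten--Reshetikhin--Turaev invariants of an arbitrary integral homology sphere are radial limits of such a block in its second variable.
These blocks satisfy the Gukov--Manolescu surgery formula, and they give convergent $q$-series for $-1/m$ surgery when $m$ is large.
The main step is to write the quantum invariants of an open book as traces of one fixed composite of Hopf algebra operations on the quantum Borel algebra. Such a trace also makes sense for generic $q$.
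\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The Witten--Reshetikhin--Turaev (WRT) invariants of a closed $3$-manifold are defined only at roots of unity.
Gukov--Pei--Putrov--Vafa~\cite{GPPV} conjectured that they are radial limits of $q$-series with integer coefficients, the homological blocks, and constructed these series for negative definite plumbed manifolds.
The model case is the theorem of Lawrence--Zagier~\cite{LZ} on the Poincar\'e sphere.
The radial limit formula was proved for Seifert homology spheres in \cite{AM,FIMT}, for H-graphs in \cite{MM}, for a larger class of plumbed homology spheres by Murakami~\cite{Mu1}, and for all negative definite plumbings in \cite{Mu2}.
The method of \cite{Mu1} is to put $q$ equal to a root of unity inside the block and to damp the sum with a second variable.
This gives a rational function, and the WRT invariant is its value at a point where it turns out to be regular.

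For a general $3$-manifold, the first problem is to construct the blocks.
Gukov--Manolescu~\cite{GM} proposed to obtain them by Dehn surgery from a series $F_K(x,q)$ attached to a knot $K$.
They conjectured that $F_K$ can be found by resumming the loop expansion of the colored Jones polynomials, and proved this for torus knots.
Park proved it for positive braid knots~\cite{P2}, for homogeneous braid knots, and for fibered knots with at most ten crossings~\cite{P3}.
He conjectured that for every fibered knot the coefficients of $F_K$ are Laurent polynomials in $q$.
Further fibered knots were treated in \cite{OSSS}.
In higher rank the series was constructed for torus knots~\cite{P1} and, for $\mathfrak{sl}_3$, for positive braid knots~\cite{GS}.
These constructions need a special diagram of the knot.
A different approach, through $q$-Borel--Laplace summation, is studied in \cite{KMM}.
We start instead from the monodromy. This covers all fibered knots, and through open books it reaches all integral homology spheres.

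To state the results, let $\g$ be a complex simple Lie algebra with simple roots $\alpha_1,\dots,\alpha_l$ and Weyl vector $\rho$. Short roots have $(\alpha,\alpha)=2$.
For an oriented knot $K\subset S^3$ and a dominant weight $\lambda$, let $J_{K,\lambda}(q)$ be the quantum invariant of the $0$-framed knot, normalised to be $1$ for the unknot.
A positive twist acts by $q^{(\lambda,\lambda+2\rho)/2}$.
Let $\Delta(x)$ be the symmetric Alexander polynomial, with $\Delta(1)=1$.
By Rozansky~\cite{Roz} and Kricker~\cite{Kr}, there are unique rational functions $R_j\in\Q[x^{\pm\alpha},\Delta(x^\alpha)^{-1}\mid\alpha>0]$ such that for every $\lambda$
\begin{equation}\label{eq:loop}
J_{K,\lambda}(e^\hbar)=\sum_{j\ge0}R_j(x)\,\hbar^j\quad\text{in }\Q[[\hbar]],\qquad\text{where } x^\gamma=e^{(\lambda+\rho,\gamma)\hbar}.
\end{equation}
This is the loop expansion. We now regard the $x^{\alpha_i}$ as independent variables and expand each $R_j$ at $x^{\alpha_i}=0$.
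For $\slt$ we write $x$ for $x^{\alpha_1}$, so that $x=q^N$ corresponds to the $N$-dimensional representation.

\begin{conj}[{\cite[Conjecture 1.5]{GM}, \cite{P1,P3}}]\label{conj:GM}
If $K$ is fibered, then $\sum_jR_j(x)\hbar^j$ is the expansion at $q=e^\hbar$ of a power series in $x$ whose coefficients are integral Laurent polynomials in a fixed root of $q$.
\end{conj}

Our first result proves this conjecture.

\begin{thm}\label{thm:GM}
Let $K\subset S^3$ be a fibered knot of genus $g$. For every $\g$ there is a unique series
\[
Z_K^{\g}(x,q)\in x^{2g\rho}\,\Z[q^{\pm1/4}][[x^{\alpha_1},\dots,x^{\alpha_l}]]
\quad\text{with}\quad
Z_K^{\g}(x,e^\hbar)=\sum_{j\ge0}R_j(x)\,\hbar^j .
\]
For $\g=\slt$ it lies in $x^g\,\Z[q^{\pm1}][[x]]$.
\end{thm}

The series $F_K$ of \cite{GM} is the antisymmetrisation of $(x^{1/2}-x^{-1/2})Z_K^{\slt}$ under $x\mapsto x^{-1}$.

Now let $K$ be a fibered knot in any oriented integral homology sphere $M$, that is, the binding of an open book.
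We will construct an invariant $Z_{M,K}\in x^g\,\Z[q^{\pm1}][[x]]$ of the pair, with $Z_{S^3,K}=Z_K^{\slt}$. Write
\[
(x^{1/2}-x^{-1/2})\,Z_{M,K}(x,q)=\sum_{n\in\frac12+\Z}f_n(q)\,x^n,
\]
and define the \emph{homological block of the open book} by
\begin{equation}\label{eq:block}
\widehat Z_{M,K}(q,t):=\sum_{n\in\frac12+\Z}f_n(q)\,(q^n-q^{-n})\,t^n .
\end{equation}
Put $\zeta_k=e^{2\pi i/k}$ and $\zeta_k^{1/2}=\zeta_{2k}$. Let $\WRT_k(M)$ be the $SU(2)$ invariant at $\zeta_k$, with $\WRT_k(S^3)=1$.

\begin{thm}\label{thm:main}
Let $M$ be an integral homology sphere.
\begin{enumerate}
\item For every fibered knot $K\subset M$ and every $k\ge2$, the series $t^{1/2}\widehat Z_{M,K}(\zeta_k,t)$ is a rational function of $t$ which is regular at $t=1$, and
\[
\WRT_k(M)=\frac1{2(\zeta_{2k}-\zeta_{2k}^{-1})}\lim_{t\to1}\widehat Z_{M,K}(\zeta_k,t).
\]
\item There is a fibered knot $K\subset M$ for which the series $\widehat Z_{M,K}(\zeta_k,t)$ converges on $0<t<1$ for every $k$. For this knot, the limit in \textup{(i)} is a radial limit.
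\item For $m\in\Z$, let $M_m$ be the result of $-1/m$ surgery on a fibered knot $K\subset M$, and let $K_m\subset M_m$ be the core of the surgery. Then
\[
\widehat Z_{M_m,K_m}(q,t)=\sum_{n\in\frac12+\Z}q^{m(n^2-1/4)}f_n(q)\,(q^n-q^{-n})\,t^n .
\]
\item For all sufficiently large $m$, the series $\widehat Z_{M_m,K_m}(q,1)$ lies in $q^{1/2}\Z((q))$ and converges for $0<|q|<1$.
\end{enumerate}
\end{thm}

At $t=1$, part (iii) is the surgery formula of \cite{GM} up to a monomial.
For positive torus knots and $m>0$, it therefore gives the blocks of \cite{GPPV} for the resulting Brieskorn spheres.
For example, the right-handed trefoil and $m=1$ give $q^{1/2}(1-q-q^5+q^{10}-q^{11}+\cdots)$, the block of $\Sigma(2,3,7)$.
If $K$ is hyperbolic, then so is $M_m$ for large $m$.

Theorem~\ref{thm:main} extends the rational function of \cite{Mu1} to all integral homology spheres.
It is not the conjecture of \cite{GPPV} in its original form, where one first puts $t=1$ and then lets $q$ tend to $\zeta_k$.
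We do not prove that these two operations commute, nor that the $q$-series in (iv) depends only on $M_m$.

The difficulty in Conjecture~\ref{conj:GM} is that the usual state sums need not converge at $x=0$.
We write the invariant of an open book at a root of unity as a trace on the $2g$-th tensor power of the small quantum \emph{Borel} algebra.
This algebra is positively graded, and the operator is given by a formula which does not depend on the root of unity.
The same formula for generic $q$ defines $Z_{M,K}$.
The trace formula is an open book version of the equality between the invariants of Kuperberg~\cite{Ku} and Hennings~\cite{He} proved by Chang--Cui~\cite{CC}.
Related mapping class group actions were found by Meusburger--Vo\ss~\cite{MV} and, in homological form, by De~Renzi--Martel~\cite{DM}.
The grading of the Borel algebra was used for genus bounds by L\'opez-Neumann--van der Veen~\cite{LV}.

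Section~\ref{sec:notation} fixes notation for open books and Hopf algebras.
Section~\ref{sec:trace} proves the trace formula.
Section~\ref{sec:asymp} compares the generic and the finite traces near $q=1$.
Section~\ref{sec:series} treats all roots of unity for $\slt$.
The two theorems are proved in Section~\ref{sec:proof}.

\section{Basic notation for open books and Hopf algebras}\label{sec:notation}

\subsection{Surgery diagrams}

Write $S^3$ as the union of $D^2\times S^1$ and a neighbourhood of an oriented unknot $U$.
We call the $S^1$ coordinate \emph{time}, and orient it so that it links $U$ positively.
Fix $2g$ points on a diameter of $D^2$, and consider the following blackboard framed tangles in $D^2\times[0,1]$, each with either handedness.
\begin{itemize}
\item[(T1)] A curl in the strand $2i-1$.
\item[(T2)] A full twist in the band formed by the strands $2i$ and $2i+1$.
\item[(T3)] A \emph{clasp} in column $i$. The incoming strands $2i-1,2i$ are joined by a cap, the outgoing ones are joined by a cup, and the cap and the cup are hooked with two crossings.
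\end{itemize}
A \emph{chain link} is the closure $L\subset D^2\times S^1$ of a product of these tangles with at least one clasp in each column.
Each component of $L$ is born in a cup, continues as two strands, and dies at the next clasp in its column.
Its linking number with $U$ is zero.

\begin{prop}\label{prop:chain}
Let $K\subset M$ be a fibered knot of genus $g$. Then $(M,K)$ is obtained from $(S^3,U)$ by surgery on a chain link with $2g$ strands.
\end{prop}

\begin{proof}
This is a form of the tangle presentation of mapping class groups \cite{MP}, and we recall the argument.
The solid torus glued to a component $L_j$ is $(\text{meridian})\times D_j$, where the boundary of the disc $D_j$ is identified with $L_j$.
Join the two points of $L_j$ of the same age by a chord of $D_j$.
Away from the clasps, the level disc with $2g$ holes and the annuli $(\text{meridian})\times(\text{chord})$ form a surface $\Sigma$ of genus $g$ with one boundary component.
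The exterior of a clasp is the exterior $T^2\times[0,1]$ of the Hopf link with a vertical arc removed.
It is therefore also a product, and it carries the meridian of the cap to a curve which meets the meridian of the cup once.
Thus each tangle defines a mapping class of $\Sigma$. Surgery on $L$ gives the open book with binding $U$ whose monodromy is the product of these classes.

The tangles (T1) and (T2) give the Dehn twists, and their inverses, about the curves in the level disc which enclose the twisted strands.
The two clasps in column $i$ are mirror images under time reversal, so they give mutually inverse mapping classes of the $i$-th one-holed torus.
Conjugating (T1) by them, we obtain twists about two curves which meet once, and hence every mapping class of this torus.
We thus obtain all the Lickorish twists. These generate the mapping class group of $\Sigma$ \cite[Chapter 4]{FM}.
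Finally, we can insert a pair of inverse clasps in each column.
\end{proof}

\subsection{Quantum Borel algebras}

Put $v=q^{1/2}$, and let $Q\supset Q_+$ be the root lattice and its positive cone.
Let $H$ be the De Concini--Procesi form over $\Z[v^{\pm1}]$ of the Borel part of the quantum group.
It is generated by grouplike elements $\tau_\gamma$ $(\gamma\in Q)$ and rescaled root vectors $e_\alpha$ $(\alpha>0)$, with
$\tau_\gamma e_\alpha\tau_\gamma^{-1}=v^{(\gamma,\alpha)}e_\alpha$.
For simple $\alpha$, the coproduct of $e_\alpha$ is $e_\alpha\otimes\tau_\alpha+1\otimes e_\alpha$.
We use the following standard facts \cite{DP,Ga}.
\begin{itemize}
\item $H$ is a $Q_+$-graded Hopf algebra, with the ordered monomials $e^{\mathbf a}\tau_\gamma$ as a basis. The quotient $H/(v-1)$ is commutative, and over $\Q$ it is the coordinate ring of a Borel subgroup.
\item Let $v$ be a primitive $r$-th root of unity, with $r$ a sufficiently large prime. Then the elements $e_\alpha^r$ and $\tau_\gamma^r-1$ are central. The quotient $H_r$ by them is the Borel part of the small quantum group $u$.
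\end{itemize}
From now on, $r$ denotes such a prime and $\zeta=v^2$. Fractional powers of $\zeta$ are taken among the $r$-th roots of unity.

Let $S$ be the antipode and $\varepsilon$ the counit. Put $\kappa=\tau_{2\rho}$, and define a character $\delta$ of $H$ by $\delta(e_\alpha)=0$ and $\delta(\tau_\gamma)=v^{(2\rho,\gamma)}$.
Then $S^2$ is conjugation by $\kappa$.

\subsection{Hopf words and their traces}

\begin{dfn}
A \emph{Hopf word} is a formal expression built by composition and tensor product from the product, the coproduct, the unit, the counit, $S^{\pm1}$, permutations of factors, the elements $\kappa^{\pm1}$ and the characters $\delta^{\pm1}$.
We draw it as a directed graph.
Its \emph{matrix} $A$ is the integer matrix whose $(j,i)$ entry counts the paths from input $i$ to output $j$, with a sign $-1$ for each $S^{\pm1}$ on the path.
\end{dfn}

A Hopf word $\Phi$ with $n$ inputs and $n$ outputs acts on $H^{\otimes n}$ and on $H_r^{\otimes n}$ and preserves the degree.
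Let $x^{\deg}$ act by $x^\gamma$ in degree $\gamma$. Assume that $\det(1-A)=\pm1$, and put
\begin{equation}\label{eq:F}
F_\Phi(x,q)=\Tr(\Phi\,x^{\deg}\mid H^{\otimes n}),\qquad
F_\Phi^{(r)}(x)=\Tr(\Phi\,x^{\deg}\mid H_r^{\otimes n}).
\end{equation}
The first trace is the sum of the diagonal entries in the monomial basis.
It is finite in each degree.
Indeed, $\Phi$ sends $e^{\mathbf a}\tau_\gamma$, where $\gamma\in Q^n$, to a combination of monomials $e^{\mathbf b}\tau_{\gamma'}$ with $\gamma'-A\gamma$ in a finite set depending only on the degree. This holds for each generating operation, and hence for $\Phi$.
Since $1-A$ is invertible, we obtain
\[
F_\Phi\in\Z[v^{\pm1}][[x^{\alpha_1},\dots,x^{\alpha_l}]].
\]

\section{Calculations of quantum invariants}\label{sec:trace}

In this section we work over $\C$ at a root of unity of order $r$, and express the invariants of $(M,K)$ through $F^{(r)}_\Phi$.

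\subsection{Hennings invariants}

Let $D=H_r^{*\mathrm{cop}}\otimes H_r$ be the Drinfeld double \cite[Chapter IX]{Ka}. In Sweedler's notation, and with dual bases $h_i$, $h^i$ over which we sum,
\begin{equation}\label{eq:double}
h\,f=f\bigl(S^{-1}(h_{(3)})\,\cdot\,h_{(1)}\bigr)\,h_{(2)},\qquad
R=h_i\otimes h^i,\qquad R^{-1}=S(h_i)\otimes h^i .
\end{equation}
The Hopf algebra $D$ is factorizable and has a unique ribbon structure. Its pivotal element $G$ satisfies $G^2=\delta^{\pm1}\kappa^{\pm1}$, with signs independent of $r$ \cite{KR}.
There is a surjection of ribbon Hopf algebras $D\to u$, obtained by putting every central grouplike element equal to $1$.
The map $\chi\mapsto(\chi\otimes\id)(R_{21}R)$ is a bijection from the characters of $D$ to the group $C$ of central grouplike elements \cite{Sch}.
In particular, each character has trivial double braiding with every $u$-module.

We recall the Hennings invariant \cite{He,Ly}.
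Orient a diagram of $L\cup U$.
At each crossing put $h^i$ on the underpass, and put $h_i$ or $S(h_i)$ on the overpass according as the crossing is positive or negative.
Put $G^{\pm1}$ at the appropriate turning points, and multiply the labels along each component from right to left.
On each component of $L$ apply the trace $d\mapsto\int dG$, where $\int$ is a right integral on $D$.
Divide by $p_+^{\sigma_+}p_-^{\sigma_-}$, where $p_\pm$ is the value of the $\pm1$-framed unknot and $(\sigma_+,\sigma_-)$ is the signature of $L$.
If $U$ is cut open, the result is a central element of $D$.
We write $J_\lambda(M,K)$ for the scalar by which it acts on the simple $u$-module $V_\lambda$.
We use only modules of non-zero quantum dimension.
The scalar is then an invariant of $(M,K)$, and
\begin{equation}\label{eq:S3}
J_\lambda(S^3,K)=J_{K,\lambda}(\zeta).
\end{equation}
For $\slt$ we index the modules by their dimensions and write $J_N(M,K)$, where $1\le N<r$.

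Habiro~\cite{Ha2} constructed an element $J_M$ of the ring
\[
\widehat{\Z[q]}=\varprojlim\Z[q]/((q)_n),\qquad (q)_n=(1-q)\cdots(1-q^n),
\]
whose value at each root of unity is the WRT invariant of $M$. It satisfies $J_M(1)=1$.

\begin{lem}\label{lem:WRT}
For $\slt$ we have $J_1(M,K)=J_{r-1}(M,K)=J_M(\zeta)$.
\end{lem}

\begin{proof}
The modules $V_1$ and $V_{r-1}$ are the composition factors of one baby Verma module, so a central element acts on them by the same scalar.
The number $J_1(M,K)$ is the Hennings invariant of $M$ for $D$.

Since $u$ has no non-trivial character, restriction is a bijection from the characters of $D$ to the characters of $C$.
Hence every $D$-module is uniquely a sum $\bigoplus_\chi W_\chi\otimes\chi$ with $u$-modules $W_\chi$.
The ribbon category of $D$-modules is thus the Deligne product of the category of $u$-modules and a pointed modular category.
The invariant depends only on the ribbon category \cite{Ly} and is multiplicative.
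The pointed factor contributes a normalised Gauss sum of the unimodular linking matrix, which is $1$.
For an integral homology sphere, the Hennings invariant for $u$ equals the WRT invariant by Chen--Kuppum--Srinivasan~\cite{CKS}.
\end{proof}

\subsection{A trace formula}

\begin{prop}\label{prop:trace}
Let $K$ be a fibered knot of genus $g$ in an integral homology sphere $M$.
There are a Hopf word $\Phi$ with $2g$ inputs and outputs and an integer $c$, both independent of $r$ and $\lambda$, with the following properties.
\begin{enumerate}
\item $J_\lambda(M,K)=v^{c(\rho,\rho)}\,x^{2g\rho}\,F^{(r)}_\Phi(x)$ at $x^\gamma=\zeta^{(\lambda+\rho,\gamma)}$.
\item The matrix of $\Phi$ satisfies $\det(1-xA)=\omega\,x^g\Delta(x)$, where $\omega=\det(1-A)=\pm1$.
\end{enumerate}
\end{prop}

For the proof we identify $D$ with $H_r\otimes H_r$ by means of an integral.
Let $\Lambda\in H_r$ be a left integral. Let $\ell\in H_r^*$ be the multiple of the coefficient of $\prod_\alpha e_\alpha^{r-1}$ with $\ell(\Lambda)=1$.
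The standard identities for integrals \cite[Chapter 10]{Ra} read
\begin{equation}\label{eq:int}
\begin{gathered}
z_{(1)}\ell(z_{(2)})=\ell(z),\qquad \ell(z_{(1)})z_{(2)}=\ell(z)\kappa^{-1},\qquad \ell(Sz)=\ell(z\kappa^{-1}),\\
\ell(zh)=\ell(\nu(h)z),\qquad\text{where }\nu(h)=S^{-2}(h_{(1)})\,\delta(h_{(2)}).
\end{gathered}
\end{equation}
Put $\ell_a=\ell(a\,\cdot\,)$ and $[a,b]=\ell_a\,b\in D$. The map $a\otimes b\mapsto[a,b]$ is bijective.
We can take $\int fb=f(\Lambda)\ell(b\kappa^{-1})$.
Conjugation by $\kappa$ is $S^2$ on all of $D$, so $\mu(d)=\int d\kappa$ is a trace. It is given by
\[
\mu(fb)=f(\Lambda)\ell(b),\qquad \mu([a,b])=\varepsilon(a)\ell(b).
\]

\begin{lem}\label{lem:moves}
For $a,b,h\in H_r$ we have
\begin{align}
[a,b]\,h&=[a,bh],\qquad h\,[a,b]=[\nu(h_{(1)})\,a\,S^{-1}(h_{(3)}),\,h_{(2)}b],\label{eq:m1}\\
h_i\otimes h^i[a,b]&=S(a_{(1)})\otimes[a_{(2)},b],\label{eq:m2}\\
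h_i\otimes[a,b]h^i&=S^{-1}(a_{(2)}b_{(3)})\,\kappa^{-1}b_{(1)}\otimes[a_{(1)},b_{(2)}],\label{eq:m3}\\
\mu([a,b]h_i)\,h^i&=\varepsilon(a)[b,1],\qquad
\mu([a,b]S(h_i))\,h^i=\varepsilon(a)[\nu(S^{-1}(b)\kappa^{-1}),1].\label{eq:m4}
\end{align}
All the right hand sides are Hopf words.
\end{lem}

\begin{proof}
Equation \eqref{eq:m1} follows from \eqref{eq:double} and the last identity of \eqref{eq:int}.
The first two identities of \eqref{eq:int} give
\[
z_{(1)}\ell(az_{(2)})=S(a_{(1)})\,\ell(a_{(2)}z),\qquad
\ell(az_{(1)})z_{(2)}=S^{-1}(a_{(2)})\,\kappa^{-1}\ell(a_{(1)}z).
\]
The first of these is \eqref{eq:m2}. The second is \eqref{eq:m3} for $b=1$.
The general case follows from $h_i\otimes bh^i=S^{-1}(b_{(3)})h_ib_{(1)}\otimes h^ib_{(2)}$, which is a form of \eqref{eq:double}.
The left hand sides of \eqref{eq:m4} are $\varepsilon(a)$ times the functionals $z\mapsto\ell(bz)$ and $z\mapsto\ell(bS(z))=\ell(zS^{-1}(b)\kappa^{-1})$. This gives \eqref{eq:m4}.
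\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
Choose a chain link $L$ for $(M,K)$ and orient it.

\textbf{Step 1: we may replace $G$ by $\kappa$.}
The element $G\kappa^{-1}$ is central and grouplike, so it corresponds to a character $\chi$ of $D$.
Write it as $\beta\tau$ with grouplike elements $\beta\in H_r^*$ and $\tau\in H_r$.
The braiding of $\chi$ with itself is the scalar $\theta=\beta(\tau)$. By the formula for $G^2$, this is a fixed power of $v^{(\rho,\rho)}$.
Also $\chi(G)=1$, since it is $\pm1$ and has odd order.

Replacing $G$ by $\kappa$ on $L$, including in the traces, is the same as adding a fixed framed link of meridians of $L$ colored by $\chi$.
This link can be isotoped in $M$ and passed through $K$ without changing the invariant.
Since $\chi$ is one-dimensional, saddle moves and the removal of trivial circles do not change the invariant either, and smoothing a crossing changes it by $\theta^{\pm1}$.
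The link bounds a surface in $M$, so a fixed sequence of these moves removes it.
The same argument applies to $p_\pm$.
Thus the replacement changes $J_\lambda(M,K)$ only by a fixed power of $v^{(\rho,\rho)}$.

After the replacement, $p_\pm=\mu(h^iS^n(h_i))=\ell(S^n\Lambda)$ for fixed integers $n$.
By \eqref{eq:int}, these are fixed powers of $\delta(\kappa)=v^{4(\rho,\rho)}$.

\textbf{Step 2: the operator of the tangle.}
At a given time, one component is alive in each column. Its past is an arc.
Record the product of the labels on this arc. Together these products form an element of $D^{\otimes g}=H_r^{\otimes2g}$.
As time passes, new labels multiply it on the left if they lie on the forward oriented strand, and on the right otherwise.

A label $\kappa^{\pm1}$ acts by \eqref{eq:m1}.
At a crossing, we first multiply the lower arc by $h^i$, using \eqref{eq:m2} or \eqref{eq:m3}. This produces the other label as a Hopf word, and we multiply the upper arc by it using \eqref{eq:m1}.
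We draw each curl on the side for which its underpass comes first, so that this rule applies to curls.

At a clasp, the dying arc has one underpass and one overpass.
Since $\mu$ is a trace, we can arrange its labels so that the label of the overpass is the rightmost one.
We first multiply by the other labels as above.
Then \eqref{eq:m4} evaluates the dying component and starts the new arc, which we multiply by its remaining labels using \eqref{eq:m1}.

The composite of all these maps is a Hopf word $\Phi_1$.
For fixed values of the summation indices, it is a tensor product over the columns of products of multiplications and of rank one maps $d\mapsto\mu(dd')d''$.
Each column contains such a rank one map.
The trace is therefore the product of the values of $\mu$ on the components of $L$.

\textbf{Step 3: the knot.}
Cut $U$ open so that it passes first over all $2g$ strands and then under them.
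Take the highest weight matrix coefficient in $V_\lambda$.
The highest weight vector is an eigenvector of $H_r$, and the dual covector is an eigenvector of $H_r^*$.
Hence each forward strand receives $\tau_{2\lambda}$ times a central grouplike element, and each backward strand receives the inverse. Here $2\lambda$ is read in $Q/rQ$.
So $U$ acts on each factor $D$ by conjugation by $\tau_{2\lambda}$.
By \eqref{eq:m1}, this multiplies a homogeneous $[a,b]$ by $\zeta^{(\lambda,\,2\rho+\deg a+\deg b)}$.
Let $\Phi$ be $\Phi_1$ composed with conjugation by $\kappa^{-1}$ on each factor. This replaces $\lambda$ by $\lambda+\rho$ in the last expression and proves (i).

\textbf{Step 4: the matrix.}
Write $(a_j,b_j)$ for the two coordinates attached to an arc $j$.
By Lemma~\ref{lem:moves}, a crossing of sign $\pm$ with $j$ over $i$ has the matrix $b_j\mapsto b_j\mp a_i$. A clasp of sign $\pm$ has the matrix $(a,b)\mapsto(\pm b,\mp a)$.
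In particular $\det A=1$.

Consider the linear system $w=xAw$ over $\Z[x^{\pm1}]$. It describes labellings of the lift of $L$ to $D^2\times\mathbb R$ which obey these rules and on which the deck transformation acts by $x^{-1}$.
The coordinate $a_j$ is constant along each lifted component.
Just before the death of $j$, the coordinate $b_j$ is $-\sum\pm a_i$, summed over all overpasses of $j$ except the last one.
The last overpass, at the clasp, sets the coordinate $a$ of the next component equal to $\pm b_j$.
Eliminating the $b_j$ therefore leaves one equation $\sum\pm a_i=0$ for each component, summed over all its overpasses.
The matrix of these equations is the equivariant linking matrix of $L$, which presents the Alexander module of $K$ \cite[Chapter 7]{Rol}.
All the eliminations have unit coefficients, so $\det(1-xA)$ is $\Delta(x)$ times a unit of $\Z[x^{\pm1}]$.
It has degree $2g$ and constant term $1$, which proves (ii).
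\end{proof}

\section{An asymptotic formula}\label{sec:asymp}

We now show that the two traces in \eqref{eq:F} have the same expansion near $q=1$, up to sign.
Let $\Phi$ be a Hopf word with $n$ inputs and outputs and with $\det(1-A)=\pm1$. Put
\[
\eta=v-1,\qquad d(x)=\prod_{\alpha>0}\det(1-x^\alpha A),\qquad
\calR=\Q[x^{\pm\alpha_1},\dots,x^{\pm\alpha_l},d(x)^{-1}].
\]

\begin{prop}\label{prop:asymp}
There are $c_0,c_1,\ldots\in\calR$ with the following properties.
\begin{enumerate}
\item $F_\Phi=d(x)^{-1}\sum_{j\ge0}c_j(x)\,\eta^j$.
\item Fix $m$ and $\lambda$. For all sufficiently large primes $r$, and at $x^\gamma=\zeta^{(\lambda+\rho,\gamma)}$,
\[
F^{(r)}_\Phi(x)=\frac{d(1)}{d(x)}\sum_{j<m}c_j(x)\,\eta^j\quad\text{in }\Z[\zeta]/(\eta^m)=\F_r[\eta]/(\eta^m).
\]
\end{enumerate}
\end{prop}

We prepare two lemmas.
Let $\calO_n$ be the commutative ring $\Q[e_\alpha,\tau_{\alpha_i}^{\pm1}]^{\otimes n}$, and denote its coordinates by $y_1,y_2,\dots$.
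The monomial basis embeds $H^{\otimes n}$ linearly in $\calO_n[[\eta]]$.
A \emph{differential operator along} a ring homomorphism $\psi$ is a finite sum $\sum_{\mathbf k}f_{\mathbf k}\cdot\psi\circ\partial^{\mathbf k}$.
Such operators are closed under composition and tensor product.

Let $\psi\colon\calO_n\to\calO_n$ be given by the word $\Phi$ at $v=1$, with $\kappa$ replaced by $1$.
It is a graded ring homomorphism. It satisfies $\psi(\tau_\gamma)=\tau_{A\gamma}$, and it acts by $A\otimes\id$ on the cotangent space at the point $e=0$, $\tau=1$.
These properties are checked on the generating operations.

\begin{lem}\label{lem:diff}
We have $\Phi=\sum_j\Phi^{[j]}\eta^j$, where each $\Phi^{[j]}$ is a differential operator along $\psi$.
\end{lem}

\begin{proof}
Write $\bar w$ for the value of $w$ at $\eta=0$. We prove two statements modulo $\eta^m$ by induction on $m$.
\begin{itemize}
\item[(a)] Left multiplication $L_w$ by any $w\in H^{\otimes n}$ is a differential operator.
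\item[(b)] For fixed $w_1,\dots,w_s\in H^{\otimes n}$, the map $y^{\mathbf a}\mapsto w_1^{a_1}\cdots w_s^{a_s}$ is a differential operator along $y_i\mapsto\bar w_i$. Negative exponents are allowed for invertible $w_i$.
\end{itemize}
Statement (a) is clear for $m=1$.

Assume (a) modulo $\eta^m$. On differential operators, the map $\vartheta\colon T\mapsto L_wT-T\bar w$ commutes with $T\mapsto T\bar w$.
It is locally nilpotent, since modulo $\eta$ it lowers the order.
Hence $L_w^a=\sum_k\binom ak\vartheta^k(1)\,\bar w^{a-k}$, with a number of terms bounded independently of $a$.
The function $\binom ak\bar w^{a-k}$ is the image of $\partial^ky^a/k!$. This proves (b) modulo $\eta^m$.

Assume (b) modulo $\eta^m$. It is enough to prove (a) modulo $\eta^{m+1}$ for the generators, and it is clear for $\tau_\gamma$.
Move $e_\alpha$ to its place in an ordered monomial $y^{\mathbf a}$.
We get the commutative product, together with $\eta$ times a sum of terms
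\[
\cdots e_\beta^{\,b}\,w\,e_\beta^{\,a_\beta-1-b}\cdots,\qquad
w=\eta^{-1}(e_\alpha e_\beta-e_\beta e_\alpha)\in H,\quad 0\le b<a_\beta .
\]
By (b), each term has the form $\sum_{\mathbf k}p_{\mathbf k}(\mathbf a,b)\,y^{\mathbf a+\mathbf k}$, with finitely many fixed shifts $\mathbf k$ and polynomials $p_{\mathbf k}$.
Summation over $b$ gives polynomials in $\mathbf a$.
So $L_{e_\alpha}$ is a differential operator with Laurent coefficients. Since it preserves $\calO_n$, its coefficients lie in $\calO_n$. This completes the induction.

The product, the coproduct, $S^{\pm1}$, $\varepsilon$ and $\delta^{\pm1}$ all have the form in (b).
The insertion of $\kappa^{\pm1}$ is an operator of order zero along the unit map.
\end{proof}

Extend scalars to $\calR$ and put $\psi_x=\psi\circ x^{\deg}$.

\begin{lem}\label{lem:comm}
Every differential operator along $\psi_x$ is the sum of $c\,\psi_x$, with $c\in\calR$, and finitely many commutators $fT-Tf$ and $\partial_iT-T\partial_i$. Here $f\in\calO_n$ and $T$ is a differential operator along $\psi_x$.
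\end{lem}

\begin{proof}
Filter by order, and let $f\xi^{\mathbf k}$ be the symbol of $f\psi_x\partial^{\mathbf k}$.
The two kinds of commutator multiply the symbol of $T$ by
\[
f-\psi_x(f)\qquad\text{and}\qquad\sum_j\partial_i(\psi_xy_j)\,\xi_j-\xi_i
\]
respectively. By induction on the order, it suffices to show that the quotient of $\calR\otimes\calO_n[\xi]$ by these elements is spanned by $1$.

In the quotient $\tau_\gamma=\tau_{A\gamma}$. Since $1-A$ is invertible over $\Z$, all $\tau_\gamma$ equal $1$.
Next, $\psi_x$ acts on the $n$ copies of $e_\alpha$ by $x^\alpha A$, modulo products of root vectors of smaller height.
Since $1-x^\alpha A$ is invertible over $\calR$, induction on the height shows that all $e_\alpha$ vanish.
At this point the Jacobian matrix of $\psi_x$ has the diagonal blocks $A$ and $x^\alpha A$, and no others. Hence all $\xi_i$ vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:asymp}]
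By the two lemmas, we can choose $c_j\in\calR$ with
\begin{equation}\label{eq:cj}
\Phi^{[j]}x^{\deg}=c_j\,\psi_x+(\text{commutators}).
\end{equation}

(i) An operator along $\psi_x$ has finitely many non-zero diagonal entries in each degree, as in \eqref{eq:F}. Its trace is therefore a Laurent series in $x$.
The commutators have trace zero, because the sums to be interchanged are finite in each degree.
It remains to compute $\Tr\psi_x$.
For a Laurent polynomial $f(\tau)$, the operator $\tau_\gamma\mapsto f(\tau)\tau_{A\gamma}$ has trace $f(1)$, since $\gamma\mapsto\gamma-A\gamma$ is bijective.
So we may put $\tau=1$.
Filtering by powers of the ideal $(e_\alpha)$, we may then replace $\psi_x$ by its linear part $\bigoplus_\alpha x^\alpha A$.
The trace of this map on the symmetric algebra is $d(x)^{-1}$.

(ii) For $j<m$, the identities \eqref{eq:cj} involve finitely many denominators, so they can be reduced modulo any large prime $r$.
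We can substitute for $x$, since $d(x)\equiv\pm1$ modulo $\eta$.
Over $\F_r[\eta]/(\eta^m)$, the module $H_r^{\otimes n}$ is identified with the quotient of the commutative ring by the elements $e_\alpha^r$ and $(\tau_{\alpha_i}-1)^r$.
The operators $\partial_i$ and $\psi_x$ act on this quotient, so the commutators again have trace zero.

In characteristic $r$, a linear map $B$ has trace $\det(1-B)^{r-1}$ on the symmetric algebra modulo $r$-th powers.
Indeed, this is a polynomial identity in $B$, and for diagonal matrices it follows from $1+b+\dots+b^{r-1}=(1-b)^{r-1}$.
Filtering by powers of the ideal $(e_\alpha,\tau_{\alpha_i}-1)$, we find that $\psi_x$ has trace $d(x)^{r-1}$.
This equals $d(x^r)/d(x)=d(1)/d(x)$.
\end{proof}

\section{Expressions of the traces as \texorpdfstring{$q$}{q}-hypergeometric series}\label{sec:series}

In this section $\g=\slt$. We write $F_\Phi$ explicitly and study it at every root of unity.
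Let $\Phi$ be as in Section~\ref{sec:asymp}, so that $d(x)=\det(1-xA)$ and $d(1)=\pm1$.

\subsection{Sums over flows}

Close the graph of $\Phi$ by joining each output to the corresponding input.
We call its coproduct vertices \emph{splits} and its product vertices \emph{merges}.
We represent each $S^{\pm1}$ by a marked edge.
A \emph{flow} $s$ assigns a non-negative integer $s_E$ to each edge $E$, so that the incoming and outgoing sums agree at every vertex.
Let $|s|$ be the sum of $s$ over the closing edges.
Every directed cycle uses a closing edge, and a flow is a sum of simple cycles. Hence
\begin{equation}\label{eq:flowbound}
s_E\le|s|\quad\text{for every edge }E.
\end{equation}

\begin{lem}\label{lem:flow}
There is a polynomial $P$ of degree at most two with integer coefficients such that
\begin{equation}\label{eq:flow}
F_\Phi(x,q)=\sum_s x^{|s|}\,q^{P(s)}\prod_{E\text{ marked}}(-1)^{s_E}q^{s_E(s_E-1)/2}\prod_{\text{splits}}\frac{(q)_{s_{E'}+s_{E''}}}{(q)_{s_{E'}}(q)_{s_{E''}}},
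\end{equation}
where $E'$ and $E''$ are the edges leaving the split.
The trace $F^{(r)}_\Phi$ is the same sum at $q=\zeta$, restricted to the flows with all $s_E<r$.
\end{lem}

\begin{proof}
The algebra $H$ has the basis $e^a\tau^c$, with $\tau e=qe\tau$, $\kappa=\tau$ and $\delta(\tau)=q$.
The product is $e^a\tau^c\cdot e^b\tau^{c'}=q^{bc}e^{a+b}\tau^{c+c'}$.
The coproduct of $e^n\tau^c$ is
\[
\sum_{a+b=n}\frac{(q)_n}{(q)_a(q)_b}\,e^a\tau^c\otimes e^b\tau^{a+c}.
\]
The element $S^{\pm1}(e^a\tau^c)$ is $(-1)^aq^{a(a-1)/2}e^a\tau^{-a-c}$ times a power of $q$, whose exponent is an integral quadratic polynomial in $a$ and $c$.

Expand the trace in this basis. The exponents of $e$ form a flow $s$.
If the input exponents of $\tau$ form the vector $\mathbf c$, then the output exponents are $A\mathbf c$ plus an integral affine function of $s$.
Since $\det(1-A)=\pm1$, the diagonal condition determines $\mathbf c$ as an integral affine function of $s$. This gives \eqref{eq:flow}.
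For $H_r$ we have $e^r=0$, and the same formula gives the unique solution $\mathbf c$ modulo $r$.
\end{proof}

\subsection{Rational functions at roots of unity}

\begin{dfn}
A series $Y\in\Z[q^{\pm1}][[x]]$ is \emph{admissible} if for every $k\ge1$ and every primitive $k$-th root of unity $\xi$,
\[
Y(x,\xi e^\hbar)\in\C[x,d(x^k)^{-1}][[\hbar]].
\]
\end{dfn}

The rational functions which occur are regular at $x=\xi^N$ for every $N\in\Z$. In particular the value $Y(\xi^N,\xi)$ is defined.

\begin{prop}\label{prop:adm}
The series $F_\Phi$ is admissible. Moreover, $d(x^k)F_\Phi(x,\xi)$ is the sum \eqref{eq:flow} at $q=\xi$, restricted to the flows with all $s_E<k$.
\end{prop}

\begin{proof}
Give each edge $E$ a variable weight $w_E$, and let $W$ be the weighted adjacency matrix. MacMahon's master theorem says that
\begin{equation}\label{eq:mac}
\sum_s\prod_Ew_E^{s_E}\prod_{\text{splits}}\binom{s_{E'}+s_{E''}}{s_{E'}}=\frac1{\det(1-W)}.
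\end{equation}
Put the weight $x^k$ on the closing edges, $-1$ on the marked edges and $1$ elsewhere. Then $\det(1-W)=d(x^k)$, because the graph without its closing edges is acyclic and $A$ counts its paths.

Write $s=ks'+s''$ with $0\le s''_E<k$, and fix $s''$.
We say that a split or a merge has a \emph{carry} if the two residues added there have sum at least $k$.
Summing the conservation laws over all vertices shows that splits and merges have equally many carries.

Put $q=\xi e^\hbar$. For $0\le b<k$ we have
\[
(q)_{ka+b}=a!\,(-k^2\hbar)^a\,(\xi)_b\,U_b(a,\hbar),\qquad U_b\in1+\hbar\,\C[a][[\hbar]].
\]
To see this, divide each factor $1-q^j$ by its leading term, take logarithms, and sum the resulting powers of $j$ over arithmetic progressions.
Thus a split with $s'_{E'}=a$ and $s'_{E''}=a'$ contributes
\[
\frac{(a+a'+\iota)!}{a!\,a'!}\times\bigl(\text{an element of }\hbar^\iota\,\C[a,a'][[\hbar]]\bigr),
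\]
where $\iota=1$ if it has a carry and $\iota=0$ otherwise.
Also $\xi^{P(s)}=\xi^{P(s'')}$, and $(-1)^a\xi^{a(a-1)/2}$ changes sign when $a$ increases by $k$.

First suppose that there is no carry. Then $s'$ and $s''$ are flows, and $s'$ is arbitrary.
The coefficient of $\hbar^j$ is $x^{|s''|}$ times the sum \eqref{eq:mac} over $s'$, with a polynomial in $s'$ inserted.
It is obtained from $1/\det(1-W)$ by applying a polynomial in the operators $w_E\partial/\partial w_E$ and then specialising the weights.
So it lies in $\C[x,d(x^k)^{-1}]$.
For $j=0$ it is the term of \eqref{eq:flow} indexed by $s''$, divided by $d(x^k)$.

In general, pair the splits which have carries with the merges which have carries.
For each pair, insert a new split just before the old split and a new merge just after the old merge, and join them by a new edge.
The possible $s'$ correspond to the flows on the new graph which have value $1$ on the new edges.
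Each new split contributes the factor $a+a'+1$, which is the one required above.
So we apply \eqref{eq:mac} to the new graph, differentiate once in each new weight, and put the new weights equal to zero.
The denominator is again a power of $d(x^k)$.
These terms are divisible by $\hbar$, which proves the last assertion.
\end{proof}

\subsection{Values in the Habiro ring}

We use the following theorem of Habiro~\cite{Ha1,Ha2}: an element of $\widehat{\Z[q]}$ which vanishes at roots of unity of infinitely many prime orders is zero.

\begin{lem}\label{lem:habiro}
Let $Y$ be admissible and $N\in\Z$. There is an element $Y(q^N,q)\in\widehat{\Z[q]}$ whose expansion at each $q=\xi e^\hbar$ is obtained by putting $x=\xi^Ne^{N\hbar}$ in the rational coefficients of $Y(x,\xi e^\hbar)$.
\end{lem}

\begin{proof}
Let $B=\Z[q]/((q)_n)$, and let $I$ be the ideal of all $T\in B[x]$ for which $TY\in B[[x]]$ is a polynomial.
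We claim that the values $T(q^N)$, for $T\in I$, form the unit ideal of $B$.

Let $\mathfrak m\subset B$ be a maximal ideal. Let $p$ be its residue characteristic and $k$ the order of $q$ modulo $\mathfrak m$.
Write $(q)_n=\varphi_1\varphi_2$, where $\varphi_1$ collects the cyclotomic factors of orders $kp^j$ for $j\ge0$. Then $\varphi_2\notin\mathfrak m$.
Let $T_1$ be a high power of $\prod_{kp^j\le n}d(x^{kp^j})$.
By admissibility, all but finitely many coefficients of $T_1Y$ are divisible by $\varphi_1$ over $\C$, and hence over $\Z$.
So $\varphi_2T_1\in I$. Its value at $q^N$ is $\pm\varphi_2$ modulo $\mathfrak m$. This proves the claim.

Choose $T\in I$ with $T(q^N)=1$, and evaluate the polynomial $TY$ at $q^N$.
Two choices $T$ and $T'$ give the same result, since both agree with $TT'$.
The results are therefore compatible as $n$ varies. They have the stated expansions.
\end{proof}

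\begin{cor}\label{cor:unique}
Let $Y$ be admissible. Suppose that for each $N\ge1$ we have $Y(\zeta^N,\zeta)=0$ for all $\zeta$ of sufficiently large prime order. Then $Y=0$.
\end{cor}

\begin{proof}
We have $Y(q^N,q)=0$ for all $N\ge1$. Write $Y(x,e^\hbar)=\sum_jY_j(x)\hbar^j$.
Each coefficient in $\hbar$ of $\sum_jY_j(e^{N\hbar})\hbar^j$ is a polynomial in $N$, and so vanishes identically.
Hence every rational function $Y_j$ has zero Taylor series at $x=1$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\subsection{The series of a fibered knot}

Let $\Phi$, $c$ and $\omega$ be as in Proposition~\ref{prop:trace}. We first take $\g=\slt$ and define
\begin{equation}\label{eq:Z}
Z_{M,K}(x,q):=\omega\,q^{c/4}\,x^g\,F_\Phi(x,q).
\end{equation}

\begin{prop}\label{prop:Z}
The series $Z_{M,K}$ lies in $x^g\,\Z[q^{\pm1}][[x]]$, is admissible, and depends only on $(M,K)$. It satisfies
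\begin{equation}\label{eq:values}
Z_{M,K}(\zeta^N,\zeta)=J_N(M,K)\qquad(1\le N<r),
\end{equation}
and $Z_{M,K}(q,q)=Z_{M,K}(q^{-1},q)=J_M$ in $\widehat{\Z[q]}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:flow} and Proposition~\ref{prop:adm}, we have $F_\Phi(\zeta^N,\zeta)=\omega F^{(r)}_\Phi(\zeta^N)$.
Proposition~\ref{prop:trace} then gives \eqref{eq:values}.

Put $Y=\omega q^gF_\Phi(q,q)\in\widehat{\Z[q]}$.
By Lemma~\ref{lem:WRT}, the elements $q^cY^4$ and $J_M^4$ agree at all roots of unity of large prime order, so they are equal.
Expand them in $\Z[[q-1]]$. The constant terms give $Y(1)=\pm1$, and the linear terms give $4\mid c$.
Thus $Z_{M,K}$ has coefficients in $\Z[q^{\pm1}]$ and is admissible.

The polynomial $d(x)$ and the values \eqref{eq:values} depend only on $(M,K)$. By Corollary~\ref{cor:unique}, so does $Z_{M,K}$.
The last assertion follows from \eqref{eq:values} for $N=1$ and $N=r-1$, Lemma~\ref{lem:WRT}, and Habiro's theorem.
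\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GM}]
Let $M=S^3$ and let $\g$ be arbitrary. With $d(x)$ as in Section~\ref{sec:asymp}, put
\[
Z_K^\g(x,q):=d(1)\,v^{c(\rho,\rho)}\,x^{2g\rho}\,F_\Phi(x,q).
\]
Since $d(1)=\pm1$ and $2(\rho,\rho)\in\Z$, this series lies in the stated ring. For $\slt$ it is \eqref{eq:Z}.
By Proposition~\ref{prop:asymp}(i), its expansion at $q=1$ is
\begin{equation}\label{eq:exp}
v^{c(\rho,\rho)}\,x^{2g\rho}\,\frac{d(1)}{d(x)}\sum_{j\ge0}c_j(x)\,\eta^j .
\end{equation}
By Proposition~\ref{prop:trace}(ii), the coefficients lie in $\Q[x^{\pm\alpha},\Delta(x^\alpha)^{-1}\mid\alpha>0]$.

Fix $\lambda$ and $m$, and put $x^\gamma=q^{(\lambda+\rho,\gamma)}$ in \eqref{eq:exp}. We obtain an element of $\Q[[\eta]]$.
By Proposition~\ref{prop:asymp}(ii), Proposition~\ref{prop:trace}(i) and \eqref{eq:S3}, its first $m$ coefficients are congruent to those of $J_{K,\lambda}(q)$ modulo every large prime.
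They are therefore equal.
Since $m$ and $\lambda$ are arbitrary, \eqref{eq:exp} is the loop expansion \eqref{eq:loop}.
Uniqueness holds because a Laurent polynomial in $q^{1/4}$ is determined by its expansion in $\hbar$.
\end{proof}

\begin{rem}
Two further predictions follow for every fibered knot $K\subset S^3$ and $\g=\slt$.
Suppose that $\sum_ib_i(q^N,q)J_{K,N+i}(q)=0$ for all $N\ge1$, where $b_i\in\Z[x,q^{\pm1}]$.
Then Corollary~\ref{cor:unique} gives $\sum_ib_i(x,q)Z_K^{\slt}(q^ix,q)=0$, as conjectured in \cite{GM}.
Also, by Proposition~\ref{prop:adm}, $\Delta(x^k)Z_K^{\slt}(x,\zeta_k)$ is a Laurent polynomial.
This denominator was predicted in \cite{GHN}; compare \cite{Wi}.
\end{rem}

\subsection{Homological blocks}

For Theorem~\ref{thm:main}(ii) we need open books with a prescribed Alexander polynomial.

\begin{lem}\label{lem:cyclo}
Every integral homology sphere $M$ contains a fibered knot whose Alexander polynomial is a power of $x-1+x^{-1}$.
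\end{lem}

\begin{proof}
Let $\Sigma_n\subset S^3$ be the standard Heegaard surface of genus $n$ with a disc removed.
For some $n$, the manifold $M$ is obtained by cutting $S^3$ along $\Sigma_n$ and regluing by an element $\phi$ of the Torelli group \cite{Mo}.
The surface $\Sigma_n$ is the boundary connected sum of $n$ copies of $\Sigma_1$, and $\Sigma_1$ is the plumbing of two untwisted unknotted annuli.

The fiber of a trefoil is the plumbing of two Hopf bands.
At one point on the side of each band, take the boundary connected sum with the fiber of the mirror trefoil.
Let the core of each band make a detour along the core of a Hopf band in the new summand.
The detour is unknotted and lies in a separate ball, so it only cancels the twist of the band.
A neighbourhood of the two new curves is therefore isotopic to $\Sigma_1$.

Hence $\Sigma_n$ lies in the fiber of a connected sum of $3n$ trefoils.
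Composing the monodromy of this knot with $\phi$ gives an open book of $M$ with the same action on homology, and so with the same Alexander polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) By \eqref{eq:block},
\[
t^{1/2}\,\widehat Z_{M,K}(q,t)=q^{-1/2}(qt-1)\,Z_{M,K}(qt,q)-q^{1/2}(q^{-1}t-1)\,Z_{M,K}(q^{-1}t,q).
\]
By Proposition~\ref{prop:adm}, at $q=\zeta_k$ this is a rational function of $t$ with denominator $t^{gk}\Delta(t^k)$.
It is regular at $t=1$. By Proposition~\ref{prop:Z}, its value there is $2(\zeta_{2k}-\zeta_{2k}^{-1})J_M(\zeta_k)$, and $J_M(\zeta_k)=\WRT_k(M)$.

(ii) For the knot of Lemma~\ref{lem:cyclo}, all the poles of this rational function lie on $|t|=1$.

(iii) Let $L$ be a chain link for $(M,K)$.
By a Rolfsen twist along $U$, the pair $(M_m,K_m)$ is presented by $L$ with $m$ positive full twists inserted in the band of all $2g$ strands.
This changes neither the linking matrix nor the Alexander polynomial.

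Carry out Step 2 of the proof of Proposition~\ref{prop:trace} with the pivotal element $G$.
The operator $T$ of the open tangle is then Lyubashenko's operator on $W=D^{\otimes g}$. It commutes with the adjoint action of $D$, and the full twist acts by the ribbon twist of $W$ \cite{Ly,KL}.
Up to the signature factor, $J_N(M_m,K_m)$ is thus the value on $V_N$ of a meridian of $U$ which has color $W$, framing $m$, and the coupon $T$.

Decompose $W$ into generalised eigenspaces of $T$, and then into composition factors.
The group $C$ acts trivially on $W$, so these factors are among the simple $u$-modules $V_1,\dots,V_r$.
Put $x=\zeta^N$. A meridian colored by $V_b$ with $b\equiv2j-1\pmod r$ acts on $V_N$ by $(x^j-x^{1-j})/(x-1)$, and $V_b$ has twist $\zeta^{j(j-1)}$.
By \eqref{eq:values}, there are constants $a_j$, independent of $m$, such that
\begin{equation}\label{eq:twist}
(x-1)\,Z_{M_m,K_m}(x,\zeta)=\sum_{j\bmod r}a_j\,\zeta^{mj(j-1)}\,(x^j-x^{1-j})\qquad\text{whenever }x^r=1.
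\end{equation}
At $x=1$ both sides are zero.

Let $\Theta$ be the operator $x^j\mapsto q^{mj(j-1)}x^j$.
At $q=\xi e^\hbar$, each coefficient in $\hbar$ of $q^{mj(j-1)}$ is a periodic function of $j$ times a polynomial in $j$.
So each coefficient of $\Theta$ is a combination of the substitutions $x\mapsto\xi^ix$ and powers of $x\,\partial/\partial x$.
Hence $\Theta$ preserves admissibility.
At $q=\zeta$ it is a combination of these substitutions alone, so it commutes with restriction to the $r$-th roots of unity.
By \eqref{eq:twist} and Corollary~\ref{cor:unique},
\[
(x-1)\,Z_{M_m,K_m}=\Theta\bigl((x-1)\,Z_{M,K}\bigr).
\]
Since $j(j-1)=n^2-1/4$ for $n=j-1/2$, this proves (iii).

(iv) By \eqref{eq:flowbound} and \eqref{eq:flow}, there is a constant $C_0$ with the following properties.
The exponents of $q$ in $f_n$ have absolute value at most $C_0(n+1)^2$, and the absolute values of its coefficients have sum at most $C_0^{\,n+1}$.
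Let $m>C_0$.
Then the order in $q$ of the $n$-th term in (iii) grows quadratically in $n$, while the sum of the absolute values of its coefficients grows at most exponentially.
So at $t=1$ the sum lies in $q^{1/2}\Z((q))$ and converges for $0<|q|<1$.
\end{proof}

\begin{thebibliography}{GPPV}

\bibitem[AM]{AM} J.~E. Andersen and W.~Misteg{\aa}rd, Resurgence analysis of quantum invariants of Seifert fibered homology spheres, \emph{J. London Math. Soc.} 105 (2022).

\bibitem[CC]{CC} L.~Chang and S.~X. Cui, On two invariants of three manifolds from Hopf algebras, \emph{Adv. Math.} 351 (2019).

\bibitem[CKS]{CKS} Q.~Chen, S.~Kuppum and P.~Srinivasan, On the relation between the WRT invariant and the Hennings invariant, \emph{Math. Proc. Cambridge Philos. Soc.} 146 (2009).

\bibitem[DP]{DP} C.~De Concini and C.~Procesi, Quantum groups, in \emph{Lecture Notes in Math.} 1565, Springer, 1993.

\bibitem[DM]{DM} M.~De Renzi and J.~Martel, Homological model for quantum representations of mapping class groups, preprint, 2022.

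\bibitem[FM]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[FIMT]{FIMT} H.~Fuji, K.~Iwaki, H.~Murakami and Y.~Terashima, Witten--Reshetikhin--Turaev function for a knot in Seifert manifolds, \emph{Comm. Math. Phys.} 386 (2021).

\bibitem[Ga]{Ga} F.~Gavarini, Quantization of Poisson groups, \emph{Pacific J. Math.} 186 (1998).

\bibitem[GS]{GS} A.~Gruen and L.~San Mart\'in Su\'arez, A large color $R$-matrix for $\mathfrak{sl}_3$, preprint.

\bibitem[GHN+]{GHN} S.~Gukov, P.-S. Hsin, H.~Nakajima, S.~Park, D.~Pei and N.~Sopenko, Rozansky--Witten geometry of Coulomb branches and logarithmic knot invariants, \emph{J. Geom. Phys.} 168 (2021).

\bibitem[GM]{GM} S.~Gukov and C.~Manolescu, A two-variable series for knot complements, \emph{Quantum Topol.} 12 (2021).

\bibitem[GPPV]{GPPV} S.~Gukov, D.~Pei, P.~Putrov and C.~Vafa, BPS spectra and 3-manifold invariants, \emph{J. Knot Theory Ramifications} 29 (2020).

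\bibitem[Ha1]{Ha1} K.~Habiro, Cyclotomic completions of polynomial rings, \emph{Publ. Res. Inst. Math. Sci.} 40 (2004).

\bibitem[Ha2]{Ha2} K.~Habiro, A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres, \emph{Invent. Math.} 171 (2008).

\bibitem[He]{He} M.~Hennings, Invariants of links and 3-manifolds obtained from Hopf algebras, \emph{J. London Math. Soc.} 54 (1996).

\bibitem[KMM]{KMM} R.~Kashaev, V.~Mangazeev and M.~Mari\~no, Analytic quantum invariants, arXiv:2610.24247.

\bibitem[Ka]{Ka} C.~Kassel, \emph{Quantum groups}, Springer, 1995.

\bibitem[KR]{KR} L.~H. Kauffman and D.~E. Radford, A necessary and sufficient condition for a finite-dimensional Drinfel'd double to be a ribbon Hopf algebra, \emph{J. Algebra} 159 (1993).

\bibitem[KL]{KL} T.~Kerler and V.~Lyubashenko, \emph{Non-semisimple topological quantum field theories for 3-manifolds with corners}, Lecture Notes in Math. 1765, Springer, 2001.

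\bibitem[Kr]{Kr} A.~Kricker, The lines of the Kontsevich integral and Rozansky's rationality conjecture, arXiv:math/0005284.

\bibitem[Ku]{Ku} G.~Kuperberg, Noninvolutory Hopf algebras and 3-manifold invariants, \emph{Duke Math. J.} 84 (1996).

\bibitem[LZ]{LZ} R.~Lawrence and D.~Zagier, Modular forms and quantum invariants of 3-manifolds, \emph{Asian J. Math.} 3 (1999).

\bibitem[LV]{LV} D.~L\'opez-Neumann and R.~van der Veen, Genus bounds from unrolled quantum groups, preprint, 2023.

\bibitem[Ly]{Ly} V.~Lyubashenko, Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity, \emph{Comm. Math. Phys.} 172 (1995).

\bibitem[MP]{MP} S.~Matveev and M.~Polyak, A geometrical presentation of the surface mapping class group and surgery, \emph{Comm. Math. Phys.} 160 (1994).

\bibitem[MV]{MV} C.~Meusburger and T.~Vo\ss, Mapping class group actions from Hopf monoids and ribbon graphs, \emph{Quantum Topol.} 12 (2021).

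\bibitem[MM]{MM} A.~Mori and Y.~Murakami, Witten--Reshetikhin--Turaev invariants, homological blocks, and quantum modular forms for unimodular plumbing H-graphs, \emph{SIGMA} 18 (2022).

\bibitem[Mo]{Mo} S.~Morita, Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I, \emph{Topology} 28 (1989).

\bibitem[Mu1]{Mu1} Y.~Murakami, Witten--Reshetikhin--Turaev invariants and homological blocks for plumbed homology spheres, arXiv preprint, 2022.

\bibitem[Mu2]{Mu2} Y.~Murakami, A proof of a conjecture of Gukov--Pei--Putrov--Vafa, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem[OSSS]{OSSS} P.~Orland, L.~San Mart\'in Su\'arez, T.~Saunders-A'Court and J.~Svoboda, Quantum invariants and fiberedness, preprint.

\bibitem[P1]{P1} S.~Park, Higher rank $\hat Z$ and $F_K$, \emph{SIGMA} 16 (2020).

\bibitem[P2]{P2} S.~Park, Large color $R$-matrix for knot complements and strange identities, \emph{J. Knot Theory Ramifications} 29 (2020).

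\bibitem[P3]{P3} S.~Park, Inverted state sums, inverted Habiro series, and indefinite theta functions, preprint, 2021.

\bibitem[Ra]{Ra} D.~E. Radford, \emph{Hopf algebras}, World Scientific, 2012.

\bibitem[Rol]{Rol} D.~Rolfsen, \emph{Knots and links}, Publish or Perish, 1976.

\bibitem[Roz]{Roz} L.~Rozansky, The universal $R$-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial, \emph{Adv. Math.} 134 (1998).

\bibitem[Sch]{Sch} H.-J. Schneider, Some properties of factorizable Hopf algebras, \emph{Proc. Amer. Math. Soc.} 129 (2001).

\bibitem[Wi]{Wi} S.~Willetts, A unification of the ADO and colored Jones polynomials of a knot, \emph{Quantum Topol.} 13 (2022).

\end{thebibliography}

\end{document}
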